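# Units in the additive theory of primes. Bounded gaps between Goldbach numbers in totally real fields

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $E(X)$ count the even integers up to $X$ which are not Goldbach numbers, that is, not sums of two primes. In 1924 Hardy and Littlewood [HL] deduced $E(X)\ll X^{1/2+\varepsilon}$ from the Generalized Riemann Hypothesis (GRH). Montgomery and Vaughan [MV] obtained an unconditional power saving in 1975. Pintz [Pi1] reached
$$E(X)<X^{0.72}\qquad (X>X_0),\tag{1.1}$$
and Pintz and Althöfer [PA] have since obtained the exponent $7/12$.

Such estimates leave room for long runs of exceptions. Kátai [Ka] and Montgomery and Vaughan [MV] showed that the Riemann Hypothesis puts a Goldbach number into every interval
$$[X,\ X+C\log^2X].\tag{1.2}$$
After the recent announcement of a proof of that hypothesis, Pintz [Pi2] found a positive proportion of Goldbach numbers in these intervals. The order $\log^2X$ has not been lowered.

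It is not known whether the gaps between Goldbach numbers are bounded. The sieve of Maynard and Tao [Ma], [Po] finds two primes among many linear forms, but here one prime has to come from the forms $x+h_i$ and the other from the forms $N-x+h_j$. The parity phenomenon stands in the way. Even the generalized Elliott–Halberstam conjecture is only known to give an alternative: either there are infinitely many twin primes, or Goldbach numbers have bounded gaps [Po].

Rademacher [Ra1] carried Goldbach's problem over to number fields. Let $K$ be totally real of degree $d$, with ring of integers $\mathcal O$. Write $x_1,\dots,x_d$ for the conjugates of $x\in K$, and put $\|x\|=\max|x_v|$. A *prime* is a generator of a non-zero prime ideal, and a *Goldbach number* is a sum of two totally positive primes. An integer is *even* if every prime ideal of norm 2 divides it, and *odd* if none does. Mitsui [Mi] proved the three primes theorem in this setting, and showed that almost all even totally positive integers are Goldbach numbers (see also the survey [Li]). We know of no number field in which bounded gaps had been established, even under GRH.

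We prove this, and more, in every totally real field of large degree. Call a totally positive $N$ *$\Theta$-balanced* if $N_v\le\Theta N_w$ for all $v,w$. Every totally positive integer becomes $\Theta(K)$-balanced after multiplication by a totally positive unit, and this operation preserves Goldbach numbers.

**Theorem 1.** *There is an absolute constant $d_0$ with the following property. For every totally real field $K$ of degree $d\ge d_0$ there is a number $C(K)$ such that, for all $\Theta,H\ge1$ and all $\Theta$-balanced $N\in\mathcal O$ of norm exceeding $X_0(K,\Theta,H)$,*
$$\#\{N'\in\mathcal O:\ \|N'-N\|\le H,\ N'\text{ is even and not a Goldbach number}\}\le C(K).\tag{1.3}$$

The bound $C(K)$ does not depend on $H$.

**Corollary 1.** *If $d\ge d_0$, then every $\Theta$-balanced integer of sufficiently large norm lies within distance $H(K)$ of a Goldbach number.*

**Corollary 2.** *If $d\ge d_0$, then every odd totally positive integer of sufficiently large norm is a sum of three totally positive primes, one of which has norm bounded in terms of $K$.*

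These results will be deduced from the next one. We call $(N;h_1,\dots,h_k)$ *admissible* if the elements $-N,h_1,\dots,h_k$ miss a residue class modulo every prime ideal.

**Theorem 2.** *There are absolute constants $k$ and $d_0$ such that the following holds. Let $K$ be totally real of degree $d\ge d_0$, let $h_1,\dots,h_k\in\mathcal O$ be distinct, and let $\Theta\ge1$. If $N\in\mathcal O$ is $\Theta$-balanced and of sufficiently large norm, and $(N;h_1,\dots,h_k)$ is admissible, then one of $N+h_1,\dots,N+h_k$ is a Goldbach number.*

The proofs are unconditional and use none of the recent work on the Riemann Hypothesis. The constant $d_0$ is computable but enormous, and $X_0$ is ineffective. The method needs many units. It says nothing about $K=\mathbb Q$, and it does not exclude isolated exceptions.

## 2. Notation. The role of the units

We embed $K$ in $\mathbb R^d$. The absolute norm is $\operatorname{Nm}$, and $p$ always stands for $\operatorname{Nm}\mathfrak p$. The functions $\mu,\varphi,\Lambda$ are defined on ideals, $\varrho$ is the residue of $\zeta_K$ at $1$, and $\mathfrak D$ is the different. Put
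$$e(x)=e^{2\pi i(x_1+\dots+x_d)},\qquad \mathbb T=\mathbb R^d/\mathfrak D^{-1},\qquad \hat g(\alpha)=\sum_{x\in\mathcal O}g(x)e(\alpha x).$$
The measure $dy$ gives $\mathcal O$ covolume $1$, and the measure on frequencies gives $\mathbb T$ mass $1$. The denominator of $\gamma\in K$ is $\mathfrak q_\gamma=\{x\in\mathcal O:x\gamma\in\mathfrak D^{-1}\}$. Let
$$\beta=10^{-4},\quad X=\operatorname{Nm}N,\quad Y=X^{1-\beta},\quad P=Y^{1/d},\quad \mathcal L=\log Y,\quad h_0=-N.\tag{2.1}$$

The order of the parameters is important. The absolute constants $k$ and $\delta\in(0,1)$ will be fixed in Section 9. We then choose absolute integers
$$m\ge\max\bigl(5^{8k},\,8\beta^{-1}\delta^{-2}\bigr),\qquad d_0\ge 4m^2/\beta.\tag{2.2}$$
Next come $K$, $\Theta$ and $h_1,\dots,h_k$. After these we take a small $\eta>0$ and a squarefree ideal $W$ depending on $\eta$. Finally $X\to\infty$.

Implied constants may depend on everything except $N$, unless they are called absolute. We write $A\approx B$ if $\limsup_{X\to\infty}|A-B|$ tends to $0$ with $\eta$. The number $\varepsilon>0$ is arbitrarily small and may change from line to line.

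A *cutoff* is a function $\omega(x)=\omega^0(x/P)$, where $\omega^0$ is fixed and smooth, takes values in $[0,1]$, and has compact support in $(1,2)^d$. Its mean on that cube is $\bar\omega$. We write $1_b$ for the indicator of the class $b \bmod W$, and put
$$\mathcal V=\frac{1}{\operatorname{Nm}W}\int_{(P,2P)^d}dy,\qquad \langle f\rangle=\frac1{\mathcal V}\sum_{x\in\mathcal O}f(x),\qquad \kappa=\frac{\varrho\,\varphi(W)}{\operatorname{Nm}W}.$$
Let $\theta(x)=\kappa\log\operatorname{Nm}x$ if $x$ is prime, and $\theta(x)=0$ otherwise. For a fixed smooth compactly supported $F:[0,\infty)\to\mathbb R$ let
$$\lambda_F(x)=\sum_{\mathfrak d\mid x,\ (\mathfrak d,W)=1}\mu(\mathfrak d)F\Bigl(\frac{\log\operatorname{Nm}\mathfrak d}{\mathcal L}\Bigr).$$
A *sieve weight* is a function $\phi=\kappa\mathcal L\lambda_F\lambda_G$. Its *level* is $\max\operatorname{supp}F+\max\operatorname{supp}G$, and we put $\bar\phi=\int_0^\infty F'G'$. We also put $\bar\theta=1$.

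Fix $F_0$ supported in $[0,\beta/4]$ with $F_0(0)=1$, and let
$$\nu=\kappa\mathcal L\lambda_{F_0}^2,\qquad C_0=\bar\nu.\tag{2.3}$$
Then $C_0$ is absolute, and $\theta\le2\nu$ on $(P,2P)^d$.

The units enter through the identity
$$N+h_i=u^{-1}(x+uh_i)+u^{-1}(uN-x).\tag{2.4}$$
Suppose that $x\in(P,2P)^d$ and that $u$ is a unit with
$$P^{-\beta}\le u_v\le P^{1-\beta}\qquad(1\le v\le d).\tag{2.5}$$
Then $\|uh_i\|=o(P)$ for $i\ge1$, and $x_v/u_v\ll X^{(1-\beta^2)/d}=o(N_v)$. So both summands in (2.4) are totally positive. It therefore suffices to find $x$, $u$ and $i\ge1$ for which $x+uh_0$ and $x+uh_i$ are prime. The original primes lie in thin boxes whose shape depends on $u$. In the variable $x$ these boxes become one cube, and the fixed differences $h_i-h_j$ become the variable differences $u(h_i-h_j)$.

## 3. Methods

We weight the pairs $(x,u)$ so that $uN-x$ is prime with probability bounded below, while the expected number of primes among the $x+uh_i$ is large. The weights are those of Maynard and Tao, which were brought to number fields in [CH]. Banks, Freiberg and Maynard [BFM] bounded the second moment of such a count by an upper bound sieve, at the cost of a constant factor. We cannot afford that factor, and we evaluate the second moment almost exactly by averaging over $u$. This rests on three principles.

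**Principle 1.** An exponential sum over suitable units is large only on a very small set $\Omega$.

**Principle 2.** The exponential sum over primes, less its main term, has almost no mass on $\Omega$.

**Principle 3.** Averaging over $u$ removes sieve weights.

Principles 1 and 2 are modelled on the treatment of powers of 2 by Linnik [Ln] and Gallagher [Ga2]. The new point is that in large degree $\Omega$ has measure nearly $1/Y$, even when the threshold $\delta$ defining it is small. Principle 3 is a Cauchy–Schwarz argument of the kind used by Green and Tao [GT] and by Conlon, Fox and Zhao [CFZ]. The exponents in all our estimates for primes have to be independent of $d$, and for this reason we prove those estimates here.

## 4. Auxiliary results

Let $\chi$ run through the primitive unitary Hecke characters of $K$, of finite or infinite order. If $\mathfrak f=\mathfrak f_\chi$ is the conductor, then $\chi((x))=\chi_f(x)\prod_v x_v^{it_v}$ for totally positive $x$ prime to $\mathfrak f$. Here $\chi_f$ is a primitive character of $(\mathcal O/\mathfrak f)^*$ and $t=t_\chi\in\mathbb R^d$. Put
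$$C(\chi)=\operatorname{Nm}\mathfrak f\ \prod_v(1+|t_v|).$$
For given $\chi_f$ the possible $t$ form a coset of the annihilator of the totally positive units, a group isomorphic to $\mathbb Z^{d-1}\times\mathbb R$. Each such $t$ belongs to as many characters as there are narrow classes. A fixed Haar measure on the annihilator thus defines a measure $d\chi$, and the set $C(\chi)\le Q$ has measure $O(Q^3)$. We call $\chi$ *polar* if $\chi=\operatorname{Nm}^{i\tau}$.

We quote two facts about the $L$-functions. One is the convexity bound in terms of $C(\chi)$ [Ra2]. The other is the prime number theorem which results, by the usual contour integration, from Coleman's zero-free region of Vinogradov–Korobov type [Co] and Siegel's theorem for $K$ [Fo].

**Theorem A.** *Let $A,B>0$. If $\operatorname{Nm}\mathfrak f_\chi\le\log^By$ and $\|t_\chi\|\le y$, then*
$$\sum_{\operatorname{Nm}\mathfrak a\le y}\Lambda(\mathfrak a)\chi(\mathfrak a)=\frac{y^{1+i\tau}}{1+i\tau}+O(y\log^{-A}y),$$
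*where the first term is present only for polar $\chi$.*

Fix $V\in C_c^\infty(0,\infty)$ equal to $1$ on $[2^{-d-1},2^{d+1}]$. For large $Z$ let
$$E(\chi)=\sum_{\mathfrak p}\chi(\mathfrak p)V(p/Z)\log p-\int_0^\infty r^{i\tau}V(r/Z)\,dr,$$
where again the integral is present only for polar $\chi$. The next theorem is a weak analogue of Gallagher's estimate [Ga1].

**Theorem B.** *We have*
$$\int_{C(\chi)\le Z^{1/100}}|E(\chi)|\,d\chi\ll Z\log^6Z.$$
*For any $A,B>0$, the characters with $\operatorname{Nm}\mathfrak f_\chi\le\log^BZ$ contribute $O(Z\log^{-A}Z)$ to this integral.*

We apply it through the following formula. Let $a(x)$ be periodic modulo $\mathfrak q$, with $\operatorname{Nm}\mathfrak q\le Z^{1/2}$. Let $\Psi\in C_c^\infty(\mathbb R_{>0}^d)$, and suppose that $V(y_1\cdots y_d/Z)=1$ on its support. Write $a^*(\chi)$ for the mean of $a\bar\chi_f$ over the reduced residues, and $\tilde\Psi(t)=\int\Psi(y)\prod y_v^{-1-it_v}dy$. Then
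$$\varrho\sum_{x\text{ prime}}a(x)\Psi(x)\log\operatorname{Nm}x=a^*(1)\int\Psi\,dy+c_K\int_{\mathfrak f_\chi\mid\mathfrak q}a^*(\chi)\tilde\Psi(t_\chi)E(\chi)\,d\chi,\tag{4.1}$$
where $c_K$ depends only on $K$. To see this, expand $a$ in characters, apply Poisson summation to the sum over the totally positive generators of each ideal, and detect the principal narrow class by characters. The polar terms give the first summand, whose constant comes from the class number formula.

Let $W_0$ be the product of the prime ideals which have norm at most $1/\eta$ or divide some $h_i-h_j$ with $1\le i<j\le k$. Let $C=(1+16k)^{256k^2}$.

**Theorem C.** *There is a squarefree multiple $W$ of $W_0$, and for each large $X$ a random unit $u\equiv1 \pmod W$ satisfying (2.5), with the following properties.*

(i) *Each value of $u$ has probability $O(\mathcal L^{-m})$.*

(ii) *Uniformly for $y,z\in\mathcal O$ with $y\ne0$ and $\|y\|,\|z\|\le X^2$,*
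$$\mathbb E\Bigl[1_{yu+z\ne0}\prod_{\mathfrak p\mid yu+z,\ \mathfrak p\nmid yW}(1+C/p)\Bigr]\le1+\eta+o(1).$$

(iii) *For fixed non-zero $h\in\mathcal O$, the set*
$$\Omega=\{\alpha\in\mathbb T:\ |\mathbb E\,e(\alpha hu)|\ge\delta\}$$
*has measure at most $Y^{9\beta-1}$.*

(iv) *There is a constant $B_0$ such that, if $\operatorname{Nm}\mathfrak q\ge\mathcal L^{B_0}$ and $\xi\in\mathbb R^d$, then $\gamma+\xi\in\Omega$ for at most $\mathcal L^{-30}\operatorname{Nm}\mathfrak q$ elements $\gamma\in(\mathfrak q\mathfrak D)^{-1}/\mathfrak D^{-1}$.*

From now on $W$ and $u$ are those of Theorem C, and $\mathbf u=(u^{(1)},\dots,u^{(4)})$ consists of independent copies of $u$. Put
$$\mathfrak S_N=\prod_{\mathfrak p\mid(N+h_1)\cdots(N+h_k),\ \mathfrak p\nmid W}(1-1/p)^{-1}.$$
A *system* is a set $\mathcal A$ of at most $8k$ vectors in $\{h_0-h_j,\dots,h_k-h_j\}^4$, for some $j\ge1$, subject to one condition. If a vector of $\mathcal A$ contains the entry $h_0-h_j$, then it contains it only once, and the $k$ vectors obtained by replacing this entry by $h_1-h_j,\dots,h_k-h_j$ also lie in $\mathcal A$. Let $r(\mathcal A)$ be the number of vectors containing $h_0-h_j$.

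**Theorem D.** *Let $\omega$ be a cutoff and $b$ any class modulo $W$. If $\mathcal A$ is a system and the sieve weights $\phi_{\mathbf a}$ have total level at most $1/2$, then*
$$\mathfrak S_N^{-r(\mathcal A)}\,\mathbb E\Bigl\langle\omega1_b\prod_{\mathbf a\in\mathcal A}\phi_{\mathbf a}(x+\mathbf a\cdot\mathbf u)\Bigr\rangle\approx\bar\omega\prod_{\mathbf a\in\mathcal A}\bar\phi_{\mathbf a}.\tag{4.2}$$
*If $b+h_0,\dots,b+h_k$ are prime to $W$ and $\phi_0,\dots,\phi_k$ have total level at most $\beta$, then*
$$\mathfrak S_N^{-1}\,\mathbb E\Bigl\langle\omega1_b\prod_{i=0}^k\phi_i(x+uh_i)\Bigr\rangle\approx\bar\omega\prod_{i=0}^k\bar\phi_i.\tag{4.3}$$
*This remains true if any one $\phi_i$ is replaced by $\theta$.*

**Theorem E.** *Let $h=h_i-h_j\ne0$ with $i,j\ge1$, let $b$ be prime to $W$, and let $g=\omega1_b(\theta-1)$ for a cutoff $\omega$. Then $\mathcal V^{-1}\int_\Omega|\hat g|^2\approx0$.*

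**Theorem F.** *In (4.3) any two of $\phi_1,\dots,\phi_k$ may be replaced by $\theta$, provided that $\bar\omega$ is replaced by $\bar\omega+O(\delta^{1/2})$ on the right. The implied constant is absolute.*

## 5. Proof of Theorem B

Put $Q=Z^{1/100}$, $U=Z^{1/10}$ and $\ell=\log Z$. Higher prime powers are negligible, so we may work with $\Lambda$. By Theorem A, the polar characters with $|\tau|\le\ell^{A+10}$ contribute $O(Z\ell^{-A})$, and we discard them.

We first record a large sieve inequality: for $R\ge U$,
$$\int_{C(\chi)\le Q}\Bigl|\sum_{\operatorname{Nm}\mathfrak a\le R}c_{\mathfrak a}\chi(\mathfrak a)\Bigr|^2d\chi\ll R\sum|c_{\mathfrak a}|^2.\tag{5.1}$$
By the convexity bound, the kernel $\sum\chi\bar\chi'(\mathfrak a)e^{-\operatorname{Nm}\mathfrak a/R}$ is $O(R^{1/2}Q)$, apart from a term $O(R|\Gamma(1+i\tau)|)$ when $\chi=\chi'\operatorname{Nm}^{i\tau}$. The integral of its modulus over $\chi'$ is therefore $O(R+R^{1/2}Q^4)=O(R)$. Duality gives (5.1).

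Write $L=L(s,\chi)$ and $-L'/L=F_1+F_2$, where $F_1$ contains the terms of norm at most $U$. Let $M=\sum_{\operatorname{Nm}\mathfrak a\le U}\mu(\mathfrak a)\chi(\mathfrak a)\operatorname{Nm}\mathfrak a^{-s}$. Then
$$-L'/L=F_2(1-LM)^2+\bigl\{F_1-(L'+LF_1)(2M-LM^2)\bigr\}.$$
We multiply by $Z^s$ and by the Mellin transform of $V$, and integrate along $\operatorname{Re}s=1+1/\ell$.

For the expression in braces we move to $\operatorname{Re}s=1/2$. This gives $O(Z^{1/2+\varepsilon}U^{3/2}Q)$ for each $\chi$, which is acceptable after integration over $\chi$. For polar $\chi$ we cross a pole at $1+i\tau$. Its residue, like the subtracted term in $E(\chi)$, is $O(Z\ell^{O(1)}|\tau|^{-A'})$ for every $A'$, and so is negligible.

The coefficients of $1-LM$ are bounded by the divisor function and vanish for norms up to $U$. A dyadic decomposition and (5.1) give
$$\int_{C(\chi)\le Q}|1-LM|^2d\chi\ll\ell^5$$
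uniformly on $\operatorname{Re}s=1+1/\ell$. Since $F_2\ll\ell$, the first assertion follows.

If $\operatorname{Nm}\mathfrak f_\chi\le\ell^B$, then Theorem A and partial summation give $F_2\ll|s|\ell^{-A-5}$, with an additional term $|s-1-i\tau|^{-1}$ for polar $\chi$. That term contributes $O(1/|\tau|)$ after integration against the Mellin transform of $V$. The second assertion follows. ∎

## 6. Proof of Theorem C

We begin with a variant of Romanoff's lemma [Ro].

**Lemma 1.** *There is a totally positive unit $\epsilon$, with some conjugate at least $2$, such that the radical $W$ of $\epsilon-1$ is divisible by $W_0$ and*
$$\sum_{\mathfrak r\ne(1),\ (\mathfrak r,W)=1}\frac{\mu^2(\mathfrak r)}{\operatorname{ord}(\mathfrak r)}\prod_{\mathfrak p\mid\mathfrak r}\frac Cp\le\eta,\tag{6.1}$$
*where $\operatorname{ord}(\mathfrak r)$ is the order of $\epsilon$ modulo $\mathfrak r$.*

**Proof.** Take a totally positive unit $\epsilon_0\equiv1\pmod{W_0}$ with a conjugate at least $2$. By Mertens' estimate,
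$$\Pi(n):=\prod_{\mathfrak p\mid\epsilon_0^n-1}(1+C/p)\ll\log^C2n.$$
For small $\sigma>0$ choose $n$ to maximize $\Pi(n)n^{-\sigma}$, and put $\epsilon=\epsilon_0^n$. From $n^\sigma\le\Pi(n)$ we get $\log n\le\sigma^{-2}$.

Give $\mathfrak r$ the weight $\prod_{\mathfrak p\mid\mathfrak r}C/p$. The ideals in (6.1) of order $j$ have total weight at most $\Pi(nj)/\Pi(n)-1\le j^\sigma-1$. Those of order at most $j$ divide $\prod_{i\le j}(\epsilon^i-1)$, and so have total weight $O(\log^C(2nj))$. We use the first bound for $j\le\sigma^{-4C}$ and the second beyond that point. The sum (6.1) is then $O(\sigma\log^2(1/\sigma)+\sigma^{2C})$, with a constant independent of $\sigma$. ∎

Let $\mathcal U$ be the group of totally positive units congruent to $1$ modulo $W$. It has rank $d-1$.

**Lemma 2.** *Let $I$ be a set of $m$ places and $D$ a positive integer. There are $\zeta_{I,1},\dots,\zeta_{I,D}\in\mathcal U$ such that, for all $v\in I$ and $r\ne r'$,*
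$$(\zeta_{I,r})_v\asymp1,\qquad|(\zeta_{I,r}-\zeta_{I,r'})_v|\gg1/D,$$
*with constants independent of $D$.*

**Proof.** The map $z\mapsto(\log z_v)_{v\in I}$ is injective on $\mathcal U$. Since $d-1>m$, its image is not discrete. The identity component of the closure of the image is a linear subspace, and is open in that closure. It therefore contains the image $\mathbf z$ of some unit other than $1$. No coordinate of $\mathbf z$ vanishes. Choose $\zeta_{I,r}$ with image sufficiently close to $r\mathbf z/D$. ∎

We now construct $u$. Let $D$ be a large constant and $B=C_1D$, where $C_1$ is large and independent of $D$. Choose $m$ disjoint groups of $\lfloor d/m\rfloor$ places. A *position* is a pair $(v,j)$, where $v$ lies in one of the groups and $j$ is an integer with
$$P^\beta\le B^j\le P^{1-2\beta}.$$
A *pattern* $\mathbf p$ consists of one position from each group. Its places are called *active*, and they form a set $I(\mathbf p)$.

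By Dirichlet's unit theorem there is $u_{\mathbf p}\in\mathcal U$ with
$$(u_{\mathbf p})_v\asymp B^j\quad\text{for }(v,j)\in\mathbf p,\qquad (u_{\mathbf p})_w\asymp\prod_{(v,j)\in\mathbf p}B^{-j/(d-m)}\quad\text{for }w\notin I(\mathbf p).$$
The constants depend only on $\mathcal U$. With $J=\lfloor\mathcal L^{1/2}\rfloor$, put
$$u=u_{\mathbf p}\,\zeta_{I(\mathbf p),r}\,\epsilon^a,\tag{6.2}$$
where $\mathbf p$, $r\in[1,D]$ and $a\in[1,J]$ are uniform and independent. Since $m/(d-m)\le\beta/2$ and the conjugates of $\epsilon^a$ are $P^{o(1)}$, condition (2.5) holds.

*Proof of* (i). Given $a$, the value of $u$ determines $\mathbf p$ up to $O(1)$ possibilities, and there are $\gg\mathcal L^m$ patterns.

*Proof of* (ii). A non-zero $yu+z$ has $O(\mathcal L)$ prime factors, so those with $p>\mathcal L^2$ contribute a factor $1+o(1)$. Expand the product over the others. For $\mathfrak r$ prime to $yW$, averaging over $a$ alone gives
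$$\mathbb P(\mathfrak r\mid yu+z)\le1/\operatorname{ord}(\mathfrak r)+1/J.$$
Lemma 1 handles the first term. The second contributes $O((\log\mathcal L)^C/J)=o(1)$.

*Proof of* (iii). Let
$$G_{\mathbf p}(\alpha)=\frac1D\sum_{r=1}^De(\alpha u_{\mathbf p}\zeta_{I(\mathbf p),r}),\qquad G=\mathbb E_{\mathbf p}G_{\mathbf p}.$$
If $\alpha\in\Omega$, then $|G(h\epsilon^a\alpha)|\ge\delta$ for some $a$. Multiplication by $h\epsilon^a$ preserves the measure on $\mathbb T$. So it is enough to show that $\{|G|\ge\delta\}$ has measure $O(Y^{8\beta-1}\mathcal L^{O(1)})$.

Fix $\alpha$ in this set. For a position $q$, let $\mathbf p[q]$ be the pattern obtained from $\mathbf p$ by substituting $q$ for the position in the same group. The $m$ entries of $\mathbf p$ are independent, so the variances of the $m$ conditional expectations of $G_{\mathbf p}$ on a single entry have sum at most $1$. Thus
$$\mathbb E_q\bigl|\mathbb E_{\mathbf p}G_{\mathbf p[q]}-G\bigr|^2\le1/m.$$
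Replacing $\mathbb E_{\mathbf p}$ by the mean over $m$ independent samples adds at most $1/m$ in expectation. Hence there are patterns $\mathbf p^1,\dots,\mathbf p^m$ with
$$\mathbb E_q\Bigl|\frac1m\sum_{i=1}^mG_{\mathbf p^i[q]}-G\Bigr|^2\le\frac2m.$$
For all but a proportion $8/(m\delta^2)\le\beta$ of the positions $q$, there is then an index $i(q)$ with
$$|G_{\mathbf p^{i(q)}[q]}(\alpha)|\ge\delta/2.\tag{6.3}$$
We also discard the positions at the places, at most $m^2$ in number, which are active in some $\mathbf p^i$. The remaining set $\mathcal Q$ contains a proportion at least $1-2\beta$ of all positions.

We claim that
$$\int_{\mathbb T}\prod_{q\in\mathcal Q}|G_{\mathbf p^{i(q)}[q]}|^2=D^{-|\mathcal Q|}.\tag{6.4}$$
Let $z_{q,1},\dots,z_{q,D}$ be the units occurring in the factor indexed by $q$. We must show that $\sum_q(z_{q,r_q}-z_{q,r'_q})=0$ forces $r_q=r'_q$ for all $q$. Suppose not. Take a place $v$ which carries a position with $r_q\ne r'_q$, and let $(v,j)$ be the highest such position.

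At $v$, the term of this position has size $\gg B^j/D$. The lower positions at $v$ contribute $O(B^{j-1})$. Both constants are independent of $D$ and $C_1$. For a position at any other place, $v$ is not active in the corresponding pattern, because of the places we discarded. These positions together contribute $O(\mathcal L)=o(B^j/D)$. If $C_1$ is large, the sum cannot vanish. This proves (6.4).

For large $D$ we have $D\ge B^{1-\beta}$, and so
$$D^{|\mathcal Q|}\gg Y^{(1-\beta)^2(1-2\beta)(1-3\beta)}\ge Y^{1-7\beta}.$$
The total number $n$ of positions is at most $\mathcal L/\log B$. There are $\mathcal L^{O(1)}$ choices for the patterns $\mathbf p^i$, and at most $(m+1)^n$ choices for $\mathcal Q$ and the indices $i(q)$. By (6.3) and (6.4), the measure of $\{|G|\ge\delta\}$ is
$$\ll\mathcal L^{O(1)}\bigl(4(m+1)\delta^{-2}\bigr)^nY^{7\beta-1}.$$
The middle factor is at most $Y^\beta$ when $D$ is large.

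*Proof of* (iv). Let $J'=\lceil250\,\delta^{-2}\log\mathcal L\rceil$. Cut the range of $a$ into runs of length $J'$, leaving over a proportion $o(1)$. A non-trivial combination of the $h\epsilon^a$ in one run, with coefficients $0,\pm1$, is non-zero because $\epsilon$ has a conjugate at least $2$. Its norm is at most $e^{O(J')}<\mathcal L^{B_0}$ for a suitable $B_0$. It therefore does not lie in $\mathfrak q$.

For a unit $u'$ and $c\in\{\pm1,\pm i\}$ put $s_a=\operatorname{Re}\,c\,e((\gamma+\xi)hu'\epsilon^a)$. The inequality $e^{\lambda s}\le\cosh\lambda+s\sinh\lambda$ for $|s|\le1$, together with orthogonality in $\gamma$, gives
$$\mathbb E_\gamma\exp\Bigl(\frac\delta2\sum_{a\text{ in a run}}s_a\Bigr)\le\cosh^{J'}(\delta/2)\le e^{\delta^2J'/8}.$$
If $\gamma+\xi\in\Omega$, then for one $c$ the mean of $s_a$ over all runs and all $u'=u_{\mathbf p}\zeta_{I(\mathbf p),r}$ is at least $\delta/2$. By convexity, the mean of the exponential over the runs and $u'$ is then at least $e^{\delta^2J'/4}$. The proportion of such $\gamma$ is at most $4e^{-\delta^2J'/8}\le\mathcal L^{-30}$. ∎

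## 7. Proof of Theorems D and E

**Lemma 3.** *Let $c_1,\dots,c_n\in\mathcal O$ be distinct, with $n\le8k$ and $\|c_j\|\le X^2$. Let $n_{\mathfrak p}$ be the number of classes they occupy modulo $\mathfrak p$, and put*
$$\mathfrak S(c)=\prod_{\mathfrak p\nmid W}(1-n_{\mathfrak p}/p)(1-1/p)^{-n}.$$
*If the sieve weights $\phi_j$ have total level at most $1/2$, then*
$$\Bigl\langle\omega1_b\prod_j\phi_j(x+c_j)\Bigr\rangle=\bar\omega\,\mathfrak S(c)\prod_j\bar\phi_j+O(\mathcal L^{-1/3}).\tag{7.1}$$
*Suppose in addition that the total level is at most $\beta$, that $b+c_1$ is prime to $W$, and that either $\|c_1\|=o(P)$ or $c_1=-uN$ with $u$ as in (2.5). Then $\phi_1$ may be replaced by $\theta$.*

**Proof.** Expand the divisor sums. Each term restricts $x$ to at most one class modulo $W\mathfrak q$, where $\mathfrak q$ is the least common multiple of the divisors. Suppose first that $\theta$ is absent. The non-zero vectors of $(W\mathfrak q\mathfrak D)^{-1}$ have length $\gg P^{-1/2}$. By Poisson summation, a class contributes $\bar\omega/\operatorname{Nm}\mathfrak q$, with an error smaller than any power of $Y$.

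Suppose next that $\phi_1=\theta$ and $c_1=-uN$. We substitute $y=N-u^{-1}x$ and use (4.1) with $Z=X$ and $\Psi(y)=\omega(u(N-y))$. Put $R_v=u_vN_v/P$, so that $R_v\ge1$ and $\prod R_v=X/Y=X^\beta$. Then
$$\tilde\Psi(t)\ll\frac YX\prod_v(1+|t_v|/R_v)^{-A}$$
for every $A$, and only characters with $C(\chi)\le X^{3\beta}$ matter. A reduced class has main term $\bar\omega/\varphi(\mathfrak q)$, and the other classes contain no primes. Summing the errors over all divisors, we obtain
$$\ll\frac{\mathcal L^{O(1)}}X\int_{C(\chi)\le X^{1/100}}(\operatorname{Nm}\mathfrak f_\chi)^{-1/2}|E(\chi)|\,d\chi\ll\mathcal L^{-1}$$
by the two parts of Theorem B. The case $\|c_1\|=o(P)$ is the same, with $Z=Y$ and $R_v=1$.

It remains to sum the main terms. Let $\phi_j=\kappa\mathcal L\lambda_{F_j}\lambda_{G_j}$. Write $F_j(t)=\int f_j(\tau)e^{-(1+i\tau)t}d\tau$ with $f_j$ rapidly decreasing, and treat $G_j$ likewise with a variable $\tau'$. Put $z_j=(1+i\tau_j)/\mathcal L$ and $z'_j=(1+i\tau'_j)/\mathcal L$. The sum over the divisors becomes an Euler product over $\mathfrak p\nmid W$, with factors
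$$\mathbb E_{x\bmod\mathfrak p}\prod_j\bigl(1-a_j1_{\mathfrak p\mid x+c_j}\bigr)=:H_{\mathfrak p}\prod_j(1-a_j/p),\qquad a_j=1-(1-p^{-z_j})(1-p^{-z'_j}).$$
If $\phi_1=\theta$, we take $a_1=1$ and divide by $1-1/p$. The product is $O(\mathcal L^{O(1)})$, so we may assume $|\tau_j|,|\tau'_j|\le\mathcal L^{1/2}$.

Let $\Delta=\prod_{i<j}(c_i-c_j)$. As a function of the $a_j$, the quantity $H_{\mathfrak p}-1$ and its derivatives are $O(p^{-2})$ if $\mathfrak p\nmid\Delta$, and $O(p^{-1})$ otherwise. Moreover $a_j-1\ll\mathcal L^{-1/2}\log p$ and $\operatorname{Nm}\Delta\le X^{O(1)}$. Hence
$$\prod_{\mathfrak p\nmid W}H_{\mathfrak p}=\mathfrak S(c)+O\bigl(\mathcal L^{-1/2}(\log\mathcal L)^{O(1)}\bigr),\qquad\mathfrak S(c)\ll(\log\mathcal L)^{O(1)}.$$
Comparison with $\zeta_K(1+z_j+z'_j)/\bigl(\zeta_K(1+z_j)\zeta_K(1+z'_j)\bigr)$ gives
$$\kappa\mathcal L\prod_{\mathfrak p\nmid W}(1-a_j/p)=\bigl(1+O(\mathcal L^{-1/2})\bigr)\frac{(1+i\tau_j)(1+i\tau'_j)}{2+i\tau_j+i\tau'_j}.$$
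The last fraction integrates to $\int F_j'G_j'$, and (7.1) follows. ∎

**Proof of Theorem D.** Let $n=|\mathcal A|$. By Theorem C(i), two of the shifts $\mathbf a\cdot\mathbf u$ coincide with probability $O(\mathcal L^{-m})$. Taking absolute values in the divisor sums bounds the average over $x$ by $O(\mathcal L^{n+4^n})$. By (2.2) these cases contribute $o(1)$. In the other cases we use Lemma 3.

Let $n^0_{\mathfrak p}$ be the number of distinct vectors of $\mathcal A$ modulo $\mathfrak p\nmid W$. If $\mathfrak p$ divides no $N+h_i$, then $n^0_{\mathfrak p}=n$. Otherwise $h_0\equiv h_i$ for some $i\ge1$, and the definition of a system gives $n^0_{\mathfrak p}=n-r(\mathcal A)$. Since $p>1/\eta$,
$$\mathfrak S^0:=\prod_{\mathfrak p\nmid W}(1-n^0_{\mathfrak p}/p)(1-1/p)^{-n}\quad\text{satisfies}\quad\mathfrak S^0\,\mathfrak S_N^{-r(\mathcal A)}\approx1.$$

We always have $n_{\mathfrak p}\le n^0_{\mathfrak p}$. If the inequality is strict, then for some $\mathbf a\ne\mathbf a'$ the ideal $\mathfrak p$ divides $(\mathbf a-\mathbf a')\cdot\mathbf u$ but fails to divide some entry of $\mathbf a-\mathbf a'$. Each such prime multiplies $\mathfrak S(c)/\mathfrak S^0$ by a factor between $1$ and $1+16k/p$. There are at most $256k^2$ choices of the pair and the entry. Hölder's inequality and Theorem C(ii) show that the expectation of $\mathfrak S(c)/\mathfrak S^0$ is $\approx1$. This proves (4.2).

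The shifts in (4.3) are a translate of those of the system $\{(h_i-h_1,0,0,0):0\le i\le k\}$, which has $r=1$. So the same argument proves (4.3), with or without $\theta$. ∎

For Theorem E we need Vinogradov's estimate in the following form. Put
$$\Xi(\xi)=\prod_v(1+P|\xi_v|),\qquad Z=Y^{5\beta}.$$

**Lemma 4.** *If $\bigl|\sum_x\omega(x)\theta(x)e(\alpha x)\bigr|\ge Y/Z$, then $\alpha=\gamma+\xi$ with $\gamma\in K$ and $\operatorname{Nm}\mathfrak q_\gamma\cdot\Xi(\xi)\ll Y^\varepsilon Z^3$.*

**Proof.** Use Vaughan's identity for ideals with both parameters $Y^{1/10}$. Split the resulting sums dyadically and by ideal classes. We obtain an integral ideal $\mathfrak c$ from a fixed finite set, and $M\ll Y^{1/2}$, such that
$$\Bigl|\sum_{l\in\mathfrak c}\ \sum_{n\in\mathfrak c^{-1}}a_lb_n\,\omega(ln)e(\alpha ln)\Bigr|\gg Y^{1-\varepsilon}/Z.$$
Here $|l_v|\asymp M^{1/d}$ for all $v$, and $a_l,b_n\ll Y^\varepsilon$. If $M<Y^{1/10}$, then $b_n$ is $1$ or $\log\operatorname{Nm}(n\mathfrak c)$.

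Call a non-zero $l\in\mathfrak c$ *good* if
$$\|\alpha l-z\|\le Y^\varepsilon M^{1/d}/P\quad\text{for some }z\in\mathfrak c\mathfrak D^{-1}.\tag{7.2}$$
If $M<Y^{1/10}$, Poisson summation shows that the sum over $n$ is negligible unless $l$ is good. So there are $\gg MY^{-\varepsilon}/Z$ good elements with $\|l\|\ll M^{1/d}$.

If $M\ge Y^{1/10}$, cut the range of $l$ into $O(Z)$ cubes of volume $M/Z$, and keep the cube with the largest contribution. Apply Cauchy's inequality in $n$, and then Poisson summation. We find $\gg(M/Z)^2Y^{-\varepsilon}Z^{-2}$ pairs in this cube whose difference is zero or good. So there are $\gg MY^{-\varepsilon}Z^{-3}$ good elements with $\|l\|\ll(M/Z)^{1/d}$.

In either case, two of these good elements satisfy $\|lz'-l'z\|=o(1)$. As $lz'-l'z$ lies in the fixed lattice $\mathfrak c^2\mathfrak D^{-1}$, it is zero. Hence $\gamma=z/l$ is the same for all of them. Put $\xi=\alpha-\gamma$. These elements lie in $\mathfrak q_\gamma$ and, by (7.2), in the box
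$$|l_v|\ll Y^\varepsilon M^{1/d}/(1+P|\xi_v|).$$
A box of volume $R$ centred at $0$ contains $O(R/\operatorname{Nm}\mathfrak q)$ non-zero elements of an ideal $\mathfrak q$, because non-zero elements and differences have norm at least $\operatorname{Nm}\mathfrak q$. Comparing the two counts proves the lemma. ∎

**Proof of Theorem E.** Let $Q=Z^4$, and let $\mathfrak M$ consist of the points $\gamma+\xi$ with $\operatorname{Nm}\mathfrak q_\gamma\cdot\Xi(\xi)\le Q$. Put $I(\xi)=\int\omega(y)e(\xi y)\,dy$, so that $I(\xi)\ll Y\,\Xi(\xi)^{-A}$ for every $A$. By Poisson summation,
$$\widehat{\omega1_b}(\alpha)=\frac1{\operatorname{Nm}W}\sum_{\gamma'\in(W\mathfrak D)^{-1}}e(\gamma'b)I(\alpha-\gamma').\tag{7.3}$$
This is negligible outside $\mathfrak M$. Expanding $1_b$ in additive characters and using Lemma 4, we get $\hat g\ll Y/Z$ there. By Theorem C(iii),
$$\int_{\Omega\setminus\mathfrak M}|\hat g|^2\ll Y^{9\beta-1}Y^{2-10\beta}=o(Y).$$

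At a point $\gamma+\xi\in\mathfrak M$ we apply (4.1) at the scale $Y$, with $a(x)=1_b(x)e(\gamma x)$ and $\Psi_\xi(y)=\omega(y)e(\xi y)$. Write $\mathfrak q=\mathfrak q_\gamma$.

Consider first the integral over $\chi$. The transform $\tilde\Psi_\xi(t)$ is negligible unless $|t_v|\le Y^\varepsilon(1+P|\xi_v|)$ for all $v$. So we may restrict to $C(\chi)\le Y^{1/100}$. The standard bound for Gauss sums and Plancherel's formula give
$$a^*(\chi)\ll\frac{(\operatorname{Nm}\mathfrak f_\chi)^{1/2}}{\varphi(\mathfrak q)},\qquad\int|\tilde\Psi_\xi(t)|^2d\xi\ll\frac1Y.$$
Let $\sigma(\mathfrak q)=\mathcal L^{-30}$ if $\operatorname{Nm}\mathfrak q\ge\mathcal L^{B_0}$, and $\sigma(\mathfrak q)=1$ otherwise. By Theorem C(iv) and Minkowski's inequality, the norm of this part in $L^2(\Omega\cap\mathfrak M)$ is
$$\ll Y^{-1/2}\int_{C(\chi)\le Y^{1/100}}|E(\chi)|\Biggl(\sum_{\operatorname{Nm}\mathfrak q\le Q,\ \mathfrak f_\chi\mid W\mathfrak q}\frac{\operatorname{Nm}(\mathfrak f_\chi\mathfrak q)}{\varphi(\mathfrak q)^2}\,\sigma(\mathfrak q)\Biggr)^{1/2}d\chi.$$
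The inner sum is $O(\mathcal L^2)$, and it is $O(\mathcal L^{-28})$ when $\operatorname{Nm}\mathfrak f_\chi>\mathcal L^{B_0+1}$. By Theorem B the whole expression is $o(Y^{1/2})$.

There remain the main term of (4.1) and the sum (7.3). If $\gamma'\ne\gamma$, then $\operatorname{Nm}(\gamma-\gamma')\gg1/Q$, and so $\Xi(\gamma+\xi-\gamma')\gg Y/Q^2$. These terms of (7.3) are negligible. If $\mathfrak q\mid W$, the term $\gamma'=\gamma$ cancels the main term exactly.

For other $\mathfrak q$, the evaluation of Ramanujan sums shows that the main term vanishes unless $\mathfrak q$ is squarefree. Its contribution to $\hat g$ then has modulus $|I(\xi)|/(\varphi(\mathfrak r)\operatorname{Nm}W)$, where $\mathfrak r=\mathfrak q/(\mathfrak q,W)\ne(1)$. Since $\mathfrak r$ is prime to $h$, orthogonality gives
$$\#\{\gamma\in(W\mathfrak r\mathfrak D)^{-1}/\mathfrak D^{-1}:\gamma+\xi\in\Omega\}\le\delta^{-2}\operatorname{Nm}(W\mathfrak r)\,\mathbb P(\mathfrak r\mid u^{(1)}-u^{(2)}).$$
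Also $\int|I|^2\le\mathcal V\operatorname{Nm}W$. So the squared norm of the remaining part is at most
$$\mathcal V\delta^{-2}\sum_{\substack{1<\operatorname{Nm}\mathfrak r\le Q\\(\mathfrak r,W)=1}}\mu^2(\mathfrak r)\,\mathbb P(\mathfrak r\mid u^{(1)}-u^{(2)})\prod_{\mathfrak p\mid\mathfrak r}\frac4p\le\mathcal V\delta^{-2}(\eta+o(1)),$$
by parts (i) and (ii) of Theorem C. ∎

## 8. Proof of Theorem F

We may assume that $\phi_1$ and $\phi_2$ are replaced. Put $h=h_2-h_1$ and $b_i=b+h_i$. Choose a cutoff $\omega_1$ equal to $1$ near the support of $\omega$, and a cutoff $\omega_2$ equal to $1$ near the support of $\omega_1$. Let
$$f=\omega1_{b_1}\theta,\qquad f_1=\omega_11_{b_2}\theta,$$
$$V_u(x)=\mathfrak S_N^{-1}\prod_{l\ne1,2}\phi_l\bigl(x+u(h_l-h_1)\bigr),\qquad\bar V=\prod_{l\ne1,2}\bar\phi_l,$$
where the products include $l=0$. Lemma 3 gives $\langle f\rangle=\bar\omega+o(1)$ and $\langle f_1\rangle\le1+o(1)$.

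Translation by $uh_1$ changes $\omega$ by $O(P^{-\beta})$, and all the weights are $O(Y^\varepsilon)$. Up to $o(1)$, the quantity to be evaluated is therefore
$$\mathbb E\langle f(x)f_1(x+uh)V_u(x)\rangle.\tag{8.1}$$

We shall use one inequality repeatedly. Let $[\,\cdot\,]$ denote summation over $y$ against a non-negative weight, followed by expectation over the units. For a real kernel $M_y(u,u')$ put
$$\square M=\prod_{i=1,2}\ \prod_{j=3,4}M_y(u^{(i)},u^{(j)}).$$
If $a_y$ is real and $|a_y|\le A_y$, two applications of Cauchy's inequality give
$$\bigl[a_y(u)a_y(u')M_y(u,u')\bigr]^4\le[A_y(u)]^2\,[A_y(u)A_y(u')]\,\Bigl[\square M\prod_{i=1}^4A_y(u^{(i)})\Bigr].\tag{8.2}$$
Below, $y$ is always confined to one class modulo $W$ and to the set where $\omega_2=1$. We take the weight to be $\omega_2/\mathcal V$ on that class.

*Step 1: removal of $V_u$.* Let $R_u=V_u-\bar V$. Since $f\le2\nu$,
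$$\bigl(\mathbb E\langle f(x)f_1(x+uh)R_u(x)\rangle\bigr)^2\le2\langle f\rangle\bigl\langle\nu(x)\bigl(\mathbb E\,f_1(x+uh)R_u(x)\bigr)^2\bigr\rangle.$$
Expand the square and put $y=x+uh+u'h$. The last average takes the form on the left of (8.2), with
$$a_y(u)=f_1(y-uh),\qquad A_y(u)=2\nu(y-uh),\qquad M_y(u,u')=(\nu R_uR_{u'})(y-uh-u'h).$$
By (4.2), the first two factors on the right of (8.2) are bounded absolutely.

In the third factor, expand the eight factors $R=V-\bar V$. Every term contains eight factors $\nu$, at the points
$$y-u^{(i)}h\quad(1\le i\le4),\qquad y-u^{(i)}h-u^{(j)}h\quad(i\le2<j).$$
Each factor $V$ which is present belongs to an ordered pair $(i,j)$, with one index in $\{1,2\}$ and the other in $\{3,4\}$. It adds the points
$$y+u^{(i)}(h_l-h_2)+u^{(j)}(h_1-h_2)\qquad(l\ne1,2).$$
For $l=1,2$ this formula gives two of the previous eight points. So the coefficient vectors are distinct and form a system, and $r$ is the number of factors $V$ present. The total level is at most $12\beta$. By (4.2), all $2^8$ terms have the same main term apart from sign, and the signs cancel. Hence (8.1) is $\approx\bar V\langle f\,Tf_1\rangle$, where
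$$T\psi(x)=\mathbb E\,\psi(x+uh),\qquad T^*\psi(x)=\mathbb E\,\psi(x-uh).$$

*Step 2: removal of $\nu$.* Let $g=\omega_11_{b_2}(\theta-1)$ and $\psi=Tg$. Then $|g|\le2\nu+1$, and
$$\langle f\,Tf_1\rangle=\langle f\rangle+\langle f\psi\rangle.\tag{8.3}$$
By (4.2), $\langle\psi^2\rangle$ and $\langle\psi^4\rangle$ are bounded absolutely. We claim that
$$\langle(\nu-C_0)\psi^2\rangle\approx0,\qquad\langle(\nu-C_0)(T^*\psi)^2\rangle\approx0.\tag{8.4}$$
The first relation follows from (8.2) and (4.2) as in Step 1, with $a_y(u)=g(y-uh)$, $A_y(u)=(2\nu+1)(y-uh)$ and $M_y=(\nu-C_0)(y-uh-u'h)$.

For the second, take $a_y(u)=\psi(y+uh)$ and $M_y=(\nu-C_0)(y+uh+u'h)$. For each $y$, Cauchy's inequality gives
$$|\mathbb E\,a_y(u)a_y(u')M_y(u,u')|\le\bigl(\mathbb E\,a_y(u)^2\bigr)(\mathbb E\,\square M)^{1/4}.$$
We sum over $y$ by Hölder's inequality. The claim follows because $\langle\psi^4\rangle$ is bounded and $[\square M]\approx0$ by (4.2).

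*Step 3: the Fourier transform.* In this step the implied constants are absolute, and we omit terms which are $\approx0$. Cauchy's inequality and (8.4) give
$$\langle f\psi\rangle^2\le2\langle f\rangle\langle\nu\psi^2\rangle\ll\langle\psi^2\rangle$$
and
$$\langle\psi^2\rangle^2=\langle g\,T^*\psi\rangle^2\le\langle|g|\rangle\,\langle(2\nu+1)(T^*\psi)^2\rangle\ll\langle(T^*\psi)^2\rangle.$$
By Parseval's formula and Theorem E,
$$\langle(T^*\psi)^2\rangle=\frac1{\mathcal V}\int_{\mathbb T}|\hat g(\alpha)|^2|\mathbb E\,e(\alpha hu)|^4d\alpha\le\delta^2\langle\psi^2\rangle+\frac1{\mathcal V}\int_\Omega|\hat g|^2\ll\delta^2.$$
Thus $\langle f\psi\rangle\ll\delta^{1/2}$, and (8.3) completes the proof. ∎

## 9. Proof of Theorems 1 and 2

We first choose the weights, following [Ma] and [Po]. For a real function $\Phi$ of $k$ variables put
$$I=\int\Phi^2,\qquad J_i=\int\Bigl(\int\Phi\,dt_i\Bigr)^2,\qquad J_{ij}=\int\Bigl(\iint\Phi\,dt_i\,dt_j\Bigr)^2,$$
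where the outer integrals are over the remaining variables.

**Lemma 5.** *There are absolute constants $k$ and $A$, and a finite sum $\Phi(\mathbf t)=\sum_s\prod_{i=1}^kF'_{s,i}(t_i)$, with $F_{s,i}$ smooth and $\sum_i\max\operatorname{supp}F_{s,i}\le\beta/4$ for each $s$, such that*
$$I>\frac9{10},\qquad C_0\Bigl(I-\frac2A\sum_iJ_i+\frac1{A^2}\sum_iJ_i+\frac1{A^2}\sum_{i\ne j}J_{ij}\Bigr)<\frac15.\tag{9.1}$$

**Proof.** There is a bounded, compactly supported $g\ge0$ on $[0,\infty)$ with
$$\int g^2=1,\qquad\int tg(t)^2dt<\beta/4,\qquad A:=\Bigl(\int g\Bigr)^2\ge10C_0.$$
Indeed, take $g$ proportional to $(1+\lambda t)^{-1}$ on $0\le\lambda t\le e^R$, with $\lambda=8R/\beta$. As $R\to\infty$, the second integral tends to $\beta/8$ and $A\sim\beta R/8$.

Let $\Phi=\prod_ik^{1/2}g(kt_i)$ on the simplex $\sum t_i<\beta/4$, and $\Phi=0$ elsewhere. As $k\to\infty$, the law of large numbers gives $I\to1$, $kJ_i\to A$ and $k^2J_{ij}\to A^2$. The bracket in (9.1) tends to $1/A$, so (9.1) holds for some $k$. Both inequalities survive a small $L^2$ perturbation supported in the simplex. We may therefore replace $\Phi$ by a finite sum of the required form. ∎

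**Proof of Theorem 2.** By admissibility there is a class $b$ such that $b+h_0,\dots,b+h_k$ are all prime to $W$. Take a cutoff with $\bar\omega\ge1/2$, and define the non-negative weight
$$w_u(x)=\frac{\omega(x)1_b(x)}{\bar\omega\,\mathfrak S_N}\,\nu(x+uh_0)\,(\kappa\mathcal L)^k\Bigl(\sum_s\prod_{i=1}^k\lambda_{F_{s,i}}(x+uh_i)\Bigr)^2.$$
Expanding the square gives finitely many products of sieve weights, each of total level at most $\beta$. The number of these products and the values $\bar\phi_i$ are absolute.

Let $\pi_i$ be the indicator that $x+uh_i$ is prime. If $i\ge1$ and $\pi_i=1$, then $\lambda_F(x+uh_i)=F(0)=-\int F'$ and $\kappa\mathcal L=(1+o(1))\,\theta(x+uh_i)$. If $\pi_0=1$, then $\nu(x+uh_0)=(1-\beta+o(1))\,\theta(x+uh_0)$. Theorem D therefore gives
$$\mathbb E\langle w_u\rangle\approx C_0I,\qquad\mathbb E\langle w_u\pi_0\rangle\approx(1-\beta)I,\qquad\mathbb E\langle w_u\pi_i\rangle\approx C_0J_i\quad(i\ge1).$$
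For distinct $i,j\ge1$, Theorem F gives
$$\mathbb E\langle w_u\pi_i\pi_j\rangle\approx C_0J_{ij}+O(\delta^{1/2}),$$
with an absolute implied constant.

We now fix $\delta$ so small that these errors total less than $1/10$. This fixes $m$ and $d_0$ by (2.2). For small $\eta$ and large $X$, (9.1) yields
$$\mathbb E\langle w_u\pi_0\rangle>\frac45,\qquad\mathbb E\Bigl\langle w_u\Bigl(1-\frac{\pi_1+\dots+\pi_k}A\Bigr)^2\Bigr\rangle<\frac25.\tag{9.2}$$
If $\pi_0=1$ always forced $\pi_1=\dots=\pi_k=0$ on the support of the weight, the first quantity in (9.2) would be at most the second. Hence $\pi_0=\pi_i=1$ for some $x$, $u$ and $i\ge1$. By (2.4), $N+h_i$ is a Goldbach number. ∎

**Proof of Theorem 1.** Let $\mathfrak w$ be the product of the prime ideals of norm at most $k+1$, and put $C(K)=k\operatorname{Nm}\mathfrak w$. If (1.3) fails, there are $k$ even exceptions $N+h_1,\dots,N+h_k$ which are congruent modulo $\mathfrak w$ and satisfy $\|h_i\|\le H$.

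This tuple is admissible. For $p>k+1$ there is nothing to check. For $p\le k+1$ the elements $-N,h_1,\dots,h_k$ occupy at most two classes. They occupy only one if $p=2$, because $N+h_1$ is even. Only finitely many tuples $(h_i)$ satisfy $\|h_i\|\le H$, so Theorem 2 bounds the norm of $N$. ∎

Corollary 1 follows on choosing $H$ so large that every cube of side $2H$ contains more than $C(K)$ even integers.

For Corollary 2, fix $C(K)+1$ distinct totally positive primes not dividing $2$. After multiplication by a totally positive unit, we may assume that the odd integer $N$ is $\Theta(K)$-balanced. Subtracting the fixed primes from $N$ gives $C(K)+1$ even integers within a bounded distance of $N$. By Theorem 1, one of them is a Goldbach number. ∎
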